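\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\tU}{\widetilde{U}}
\newcommand{\tV}{\widetilde{V}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
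\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title[Fourier--Mukai Partners in Bounded Families]{Fourier--Mukai Partners in Bounded Families of Projective Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a smooth projective family of complex manifolds with good minimal models. We prove that if a Zariski dense set of fibers have equivalent derived categories, then all fibers are birational. This settles Kawamata's finiteness conjecture for Fourier--Mukai partners inside bounded families: up to birational equivalence for manifolds with good minimal models, and up to isomorphism for manifolds with semi-ample canonical sheaf.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{AT} Anel and To\"en showed that a complex projective manifold $X$ has at most countably many \emph{Fourier--Mukai partners}, that is, projective manifolds $Y$ whose bounded derived category of coherent sheaves $D(Y)$ is equivalent to $D(X)$. Kawamata had conjectured that the number of partners is finite \cite[Conjecture~1.5]{Kaw02}. This holds for surfaces \cite{BM01,Kaw02}, but Lesieutre \cite{Les} found infinitely many partners among the blow-ups of $\mathbb{P}^3$ in eight points. His example leaves open finiteness up to birational equivalence, and finiteness up to isomorphism for minimal manifolds.

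We study these two questions for the partners which occur in a given family. Countability does not answer them, since a countable subset of the base can be Zariski dense. We prove the following.

\begin{thmx}[= Theorem~\ref{main}]\label{A}
Let $X$ be a projective manifold, and let $f:\cY\to S$ be a smooth projective morphism with connected fibers onto an irreducible variety. Assume that some fiber has a good minimal model. If $Y_s$ is birational to a Fourier--Mukai partner of $X$ for a Zariski dense set of $s\in S$, then any two fibers of $f$ are birational.
\end{thmx}

A collection of varieties is \emph{bounded} (resp.\ \emph{birationally bounded}) if each member is isomorphic (resp.\ birational) to a fiber of one projective morphism between schemes of finite type over $\C$.

\begin{corx}\label{B}
Let $X$ be a projective manifold. Every birationally bounded collection of Fourier--Mukai partners of $X$ with good minimal models consists of finitely many birational classes.
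\end{corx}

The Kodaira dimension is a derived invariant. So by \cite{Lai} and the minimal model program for threefolds, all partners of $X$ have good minimal models as soon as $\kappa(X)\geq\max(0,\dim X-3)$. The existence of good minimal models for all non-uniruled projective manifolds has recently been announced, see \cite{LA,HL26}. Granting that result, which our proofs do not use, Corollary~\ref{B} applies to all partners of any non-uniruled $X$. We do not prove that the partners of $X$ are birationally bounded. Corollary~\ref{B} shows that, for non-uniruled $X$, this is the only thing missing from the birational form of Kawamata's conjecture. Our method does not apply to uniruled manifolds.

The closest earlier results concern manifolds with trivial canonical sheaf, where one can use the period map of the middle cohomology. Szendr\H{o}i \cite{Sze} proved finiteness theorems for polarized Calabi--Yau threefolds in this way, and Huybrechts \cite{Huy18} did so for hyperk\"ahler manifolds. The polarized Hodge structure of a Calabi--Yau threefold is a derived invariant (see \cite{OR}), so that method also reaches its partners. Serebrennikov \cite{Ser1,Ser2} showed in all dimensions that a family of $K$-trivial manifolds with a dense set of \emph{birational} fibers is isotrivial; see \cite{Ser3} for further results on minimal models. For a general $X$ the ordinary periods do not suffice. They can be constant in a family of maximal variation, as happens for surfaces with $p_g=q=0$.

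Here is an outline of the proof. We replace the periods of $X$ by those of the $m$-th roots of its $m$-canonical forms. This device goes back to the work of Nakamura--Ueno and Deligne on pluricanonical representations \cite[\S14]{Ueno}, and was used in families by Viehweg and Zuo \cite{VZ}. An equivalence $D(X)\simeq D(Y)$ matches an $m$-canonical form $\sigma$ on $X$ with a form $\tau$ on $Y$. Taking roots away from their zeros gives \'etale covers $a$, $b$ and smooth compactifications
\[
\xymatrix{
X_\sigma & \tU \ar@{_{(}->}[l] \ar[d]_{a} & \tV \ar@{^{(}->}[r] \ar[d]^{b} & Y_\tau\\
X & U=\{\sigma\neq0\} \ar@{_{(}->}[l] & V=\{\tau\neq0\} \ar@{^{(}->}[r] & Y.
}
\]
There is no reason for $X_\sigma$ and $Y_\tau$ to be derived equivalent. However, the Fourier--Mukai kernel lifts to $\tU\times\tV$. Our key result, Theorem~\ref{link}, says that the lift induces a Hodge isometry on transcendental cohomology which sends $\sigma^{1/m}$ to $\tau^{1/m}$ and has denominator dividing $(\dim X)!$. In particular the integrals $\int_X|\sigma|^{2/m}$ are derived invariants. The bound on the denominator lets us apply the theorem of Cattani--Deligne--Kaplan, which makes these integrals constant along a variety dominating $S$. Kawamata's positivity theorem then shows that the family has no birational variation.

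The second result counts isomorphism classes. It needs no hypothesis on minimal models.

\begin{thmx}\label{C}
Let $X$ be a projective manifold of dimension $n$ with semi-ample canonical sheaf. Every bounded collection of Fourier--Mukai partners of $X$ consists of finitely many isomorphism classes. In particular, for each $d$, only finitely many partners $Y$ of $X$ carry an ample divisor $L$ with $L^n\leq d$ and $K_Y\cdot L^{n-1}\leq d$.
\end{thmx}

We work over $\C$. Manifolds are connected, of dimension $n\geq1$. Equivalences are exact and $\C$-linear, and all functors between derived categories are derived. The two projections of a product are always denoted by $p$ and $q$.

\section{Roots of Pluricanonical Forms and the Locus of Hodge Classes}\label{roots}

Let $W$ be a smooth projective scheme of pure dimension $n$, possibly disconnected. Let $T(W)\subset H^n(W,\Q)$ be the smallest rational Hodge substructure whose complexification contains $H^{n,0}(W)$. Let $T(W)_\Z$ be its intersection with the image of $H^n(W,\Z)$. We use three standard properties.
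\begin{itemize}
\item[(T1)] A morphism of Hodge structures $H^n(W,\Q)\to H^n(W',\Q)$ maps $T(W)$ into $T(W')$. If it vanishes on $H^{n,0}(W)$, then it vanishes on $T(W)$.
\item[(T2)] $T(W)$ is primitive for every ample class. Hence the intersection form polarizes it, up to a sign depending only on $n$.
\item[(T3)] The lattice $T(W)_\Z$, with its Hodge structure and intersection form, is a birational invariant.
\end{itemize}
Both (T1) and (T2) follow from the minimality of $T(W)$; for (T2), note that an ample class annihilates $H^{n,0}$. For (T3), let $\pi:W'\to W$ be a birational morphism. Then $\pi^*$ and $\pi_*$ are integral, $\pi^*$ preserves the intersection form, and by (T1) they are mutually inverse on $T(W)$ and $T(W')$.

For a projective manifold $X$ put $R_m(X)=H^0(X,\omega_X^m)$ and $R(X)=\bigoplus_{m\geq0}R_m(X)$. Let $m\geq1$ and $\sigma\in R_m(X)$. Its \emph{pseudonorm} (cf.\ \cite{CY}) is
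\[
\|\sigma\|=\int_X|\sigma|^{2/m},
\]
where $|\sigma|^{2/m}=i^{n^2}\xi\wedge\bar\xi$ for any local $m$-th root $\xi$ of $\sigma$. It is continuous on $R_m(X)$, positive away from $0$, and satisfies $\|c\sigma\|=|c|^{2/m}\|\sigma\|$.

Suppose $\sigma\neq0$, and let $U$ be the complement of its zero divisor. The $m$-th roots of $\sigma$ form a $\mu_m$-torsor $a:\tU\to U$. It carries a tautological nowhere vanishing $n$-form $\alpha_\sigma$ with $\alpha_\sigma^m=a^*\sigma$. Let $X_\sigma$ be a smooth projective scheme containing $\tU$ as a dense open subset. We have
\begin{equation}\label{L2}
i^{n^2}\int_{\tU}\alpha_\sigma\wedge\bar\alpha_\sigma=m\|\sigma\|<\infty,
\end{equation}
so $\alpha_\sigma$ extends to a holomorphic form on $X_\sigma$.

\begin{defi}\label{def-link}
Let $X$ and $Y$ be projective manifolds of dimension $n$, and let $\sigma\in R_m(X)$ and $\tau\in R_m(Y)$ be nonzero. We say that $(X,\sigma)$ is \textbf{linked} to $(Y,\tau)$ if there is a morphism of rational Hodge structures $u:T(X_\sigma)\to T(Y_\tau)$ such that
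\begin{itemize}
\item[i)] $n!\,u$ maps $T(X_\sigma)_\Z$ into $T(Y_\tau)_\Z$;
\item[ii)] $u$ preserves the intersection forms;
\item[iii)] $u(\alpha_\sigma)=\alpha_\tau$.
\end{itemize}
\end{defi}

By (T3) this depends neither on the compactifications nor on the birational models of $X$ and $Y$. By \eqref{L2} it implies $\|\sigma\|=\|\tau\|$. The pseudonorm is not an algebraic function, so an equality of pseudonorms on a Zariski dense set of parameters says little by itself. For linked forms we can say more.

\begin{lem}[Constancy of the pseudonorm]\label{constant}
Let $\cY\to B$ be a smooth projective morphism with connected fibers onto a smooth irreducible variety, and let $\tau\in H^0(\cY,\omega_{\cY/B}^m)$. Suppose that a fixed pair $(X,\sigma)$ is linked to $(Y_b,\tau_b)$ for all $b$ in a Zariski dense subset $\Sigma\subset B$. Then $\|\tau_b\|=\|\sigma\|$ for every $b\in B$.
\end{lem}

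\begin{proof}
The function $b\mapsto\|\tau_b\|$ is continuous, so we may shrink $B$ at will. Form the torsor of $m$-th roots of $\tau$ over $\{\tau\neq0\}$, and embed it as a dense open subset of a smooth scheme $\cW$ projective over $B$. After shrinking, $g:\cW\to B$ is smooth, and each $W_b$ is a compactification of the root cover of $\tau_b$. The tautological form is a rational section $\beta$ of $\omega_{\cW/B}$ with no poles on the general fiber. After shrinking again, it is regular.

Let $\mathbb{P}_\Z$ be the lattice of primitive classes in $R^ng_*\Z$ modulo torsion, for some relatively ample sheaf. Put $T=T(X_\sigma)$. Then $\mathbb{H}=\Hom(T_\Z,\mathbb{P}_\Z)$ is an integral variation of Hodge structure of weight $0$. It is polarized by a positive multiple of
\[
Q(v,v')=\tr(v^\dagger v'),
\]
where $v^\dagger$ is the adjoint for the intersection forms. For $b\in\Sigma$ choose $u_b$ as in Definition~\ref{def-link}. By (T2), $v_b=n!\,u_b$ is an integral Hodge class in $\mathbb{H}_b$. Since $u_b^\dagger u_b=\id$, the number
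\[
Q(v_b,v_b)=(n!)^2\dim T=:K
\]
does not depend on $b$.

By \cite[Theorem~1.1]{CDK}, the pairs $(b,v)$ with $v\in\mathbb{H}_b$ an integral Hodge class and $Q(v,v)\leq K$ form an algebraic variety which is finite over $B$. One of its irreducible components, say $B'$, therefore contains $(b,v_b)$ for a Zariski dense set of $b$. The map $B'\to B$ is finite and surjective, so these points are Zariski dense in $B'$. Locally over $B$, the locus of Hodge classes is a disjoint union of closed analytic subsets of $B$, indexed by flat sections of $\mathbb{H}$. Hence $B'\to B$ is \'etale, and the tautological section $v$ of $\mathbb{H}$ on $B'$ is flat.

Now $v(\alpha_\sigma)$ is a flat section of the relative de Rham cohomology of $\cW\times_BB'$. It is algebraic, because the Gauss--Manin connection is regular \cite[II.5.9, II.7.9]{Del}. The algebraic section $v(\alpha_\sigma)-n!\,\beta$ vanishes at the points $(b,v_b)$ of $B'$, hence everywhere. So $\beta$ is flat, and $\int_{W_b}\beta_b\wedge\bar\beta_b$ is constant. By \eqref{L2}, $\|\tau_b\|$ is constant. Its value on $\Sigma$ is $\|\sigma\|$.
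\end{proof}

\section{Compatibility of Fourier--Mukai Kernels with Root Covers}\label{kernels}

Let $X$ and $Y$ be projective manifolds, and let $\cP\in D(X\times Y)$ be the kernel of an equivalence $D(X)\to D(Y)$. We first recall Orlov's isomorphism of canonical rings; see \cite{Orl} and \cite[Chapters~5 and~6]{Huy06}. The manifolds have the same dimension $n$, the support $Z$ of $\cP$ surjects onto both of them, and there is an isomorphism
\[
\theta:\cP\otimes p^*\omega_X\longrightarrow\cP\otimes q^*\omega_Y .
\]
Let $\theta_m:\cP\otimes p^*\omega_X^m\to\cP\otimes q^*\omega_Y^m$ be its $m$-th iterate. Convolution with $\cP$ gives equivalences from $D(X\times X)$ and from $D(Y\times Y)$ to $D(X\times Y)$. Applying them to line bundles on the diagonals, we see that multiplication by sections gives bijections
\[
R_m(X)\simeq\Hom(\cP,\cP\otimes p^*\omega_X^m),\qquad R_m(Y)\simeq\Hom(\cP,\cP\otimes q^*\omega_Y^m).
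\]
So there is a unique linear bijection $\varphi_\theta:R(X)\to R(Y)$ with
\begin{equation}\label{phi}
\theta_m\circ p^*\sigma=q^*\varphi_\theta(\sigma)\qquad\text{for }\sigma\in R_m(X).
\end{equation}
It is an isomorphism of graded rings, since multiplication by a section commutes with every morphism.

Put $\tau=\varphi_\theta(\sigma)$. By \eqref{phi} the cones of $p^*\sigma$ and $q^*\tau$ on $\cP$ are isomorphic. Comparing their supports gives the following relation, which is due to Toda \cite{Toda}:
\begin{equation}\label{support}
Z\cap p^{-1}\{\sigma=0\}=Z\cap q^{-1}\{\tau=0\}.
\end{equation}

We are free to multiply $\theta$ by a nonzero scalar. The goal of this section is the following theorem.

\begin{thm}\label{link}
One can choose $\theta$ so that $(X,\sigma)$ is linked to $(Y,\varphi_\theta(\sigma))$ for all $m\geq1$ and all nonzero $\sigma\in R_m(X)$. In particular, $\varphi_\theta:R(X)\to R(Y)$ then preserves the pseudonorms in every positive degree.
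\end{thm}

For now $\theta$ is arbitrary. Fix a nonzero $\sigma\in R_m(X)$, and put $\tau=\varphi_\theta(\sigma)$. Let $a:\tU\to U$ and $b:\tV\to V$ be the root covers, with tautological forms $\alpha=\alpha_\sigma$ and $\beta=\alpha_\tau$. By \eqref{support},
\begin{equation}\label{proper}
Z\cap(U\times Y)=Z\cap(U\times V)=Z\cap(X\times V),
\end{equation}
and this set is proper over both $U$ and $V$. The next lemma adapts to these open sets the lifting of equivalences to canonical covers, due to Bridgeland and Maciocia \cite{BM17}; see also \cite{LP}.

\begin{lem}\label{lift}
There is an object $\cQ\in D(\tU\times\tV)$, with support proper over both factors, and there are isomorphisms
\[
(a\times\id)_*\cQ\simeq(\id\times b)^*\cP\ \text{ on }U\times\tV,\qquad
(\id\times b)_*\cQ\simeq(a\times\id)^*\cP\ \text{ on }\tU\times V.
\]
The first one identifies the direct image of the multiplication map
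$p^*\alpha/q^*\beta:\cQ\otimes q^*\omega_{\tV}\to\cQ\otimes p^*\omega_{\tU}$ with the pull back of $\theta^{-1}$.
\end{lem}

\begin{proof}
Let $\widetilde\cP=(a\times b)^*\cP$. Trivializing the canonical sheaves by $\alpha$ and $\beta$ turns $\theta$ into an automorphism
\[
\vartheta=(q^*\beta)^{-1}\circ\theta\circ p^*\alpha
\]
of $\widetilde\cP$. By \eqref{phi} we have $\vartheta^m=\id$. So $e=\frac1m\sum_{j=0}^{m-1}\vartheta^j$ is an idempotent. Idempotents split in $D(\tU\times\tV)$ by \cite{BS}, and we let $\cQ$ be the image of $e$. Its support is proper over both factors by \eqref{proper}.

Put $\cP'=(\id\times b)^*\cP$ on $U\times\tV$. The decomposition $a_*\cO_{\tU}=\bigoplus_{j\in\Z/m}\omega_U^j\,\alpha^{-j}$ gives
\[
(a\times\id)_*\widetilde\cP=\bigoplus_{j\in\Z/m}G_j,\qquad G_0=\cP'.
\]
The morphism $(q^*\beta)^{-1}\circ\theta$ is pulled back from $U\times\tV$, while multiplication by $\alpha$ lowers $j$ by one. Hence $\vartheta$ maps $G_j$ isomorphically onto $G_{j-1}$. It follows that the composition
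\[
\iota:\cP'=G_0\longrightarrow(a\times\id)_*\widetilde\cP\xrightarrow{\ e\ }(a\times\id)_*\cQ
\]
is an isomorphism; its inverse is $m$ times the projection to $G_0$. Both arrows commute with $\theta$. On $\cQ$ we have $\vartheta=\id$, that is, $\theta^{-1}=p^*\alpha/q^*\beta$. This proves the statements about the first isomorphism. The second one follows by exchanging the two factors.
\end{proof}

The support of $\cQ$ is closed in the open subset
\[
\Omega=(\tU\times Y_\tau)\cup(X_\sigma\times\tV)
\]
of $X_\sigma\times Y_\tau$. We extend $\cQ$ by zero to $\Omega$, and then in any way to an object $\overline\cQ\in D(X_\sigma\times Y_\tau)$. This is possible because restriction to an open subset is essentially surjective on bounded derived categories of coherent sheaves. Define morphisms of rational Hodge structures
\begin{align*}
u&:H^n(X_\sigma,\Q)\to H^n(Y_\tau,\Q),& u(\gamma)&=q_*\bigl(p^*\gamma\cup\ch_n(\overline\cQ)\bigr),\\
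u^t&:H^n(Y_\tau,\Q)\to H^n(X_\sigma,\Q),& u^t(\delta)&=p_*\bigl(q^*\delta\cup\ch_n(\overline\cQ)\bigr).
\end{align*}

\begin{lem}\label{isometry}
The map $u$ sends $T(X_\sigma)$ into $T(Y_\tau)$ and satisfies conditions i) and ii) of Definition~\ref{def-link}.
\end{lem}

\begin{proof}
The first assertion is (T1). Condition i) holds because $n!\ch_n$ is an integral polynomial in the Chern classes. By the projection formula, $\int u(\gamma)\cup\delta=\int\gamma\cup u^t(\delta)$. So by (T1), condition ii) follows once we show that $u^tu=\id$ on $H^{n,0}(X_\sigma)$.

For a kernel $\cE$ on a product $M\times N$, write
\[
\cR(\cE)=p_{13*}\bigl(p_{12}^*\cE\otimes p_{32}^*\cE^\vee\bigr)
\]
for its convolution with its dual. Here the $p_{ij}$ are the projections of $M\times N\times M$. The inverse of our equivalence has kernel $\cP^\vee\otimes p^*\omega_X[n]$, so $\cR(\cP)[n]$ is a line bundle on the diagonal of $X\times X$.

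We claim that $\cR(\cQ)[n]$ is a line bundle on the diagonal of $\tU\times\tU$. Direct image by a finite \'etale map commutes with duals. So the two isomorphisms of Lemma~\ref{lift}, the projection formula and \eqref{proper} give
\[
(a\times\id)_*\cR(\cQ)\simeq(\id\times a)^*\bigl(\cR(\cP)|_{U\times U}\bigr).
\]
Thus $\cR(\cQ)[n]$ is a sheaf, supported on the disjoint union of the graphs of the elements of $\mu_m$, whose direct image is a line bundle on the graph of $a$. Over each connected component of the second factor $\tU$, it is therefore a line bundle on exactly one of these graphs. Let $x\in\tU$, and let $\cQ_x$ be the derived restriction of $\cQ$ to $\{x\}\times\tV$. The derived fiber of $\cR(\cQ)$ at $(x,x)$ is $\mathrm{RHom}(\cQ_x,\cQ_x)$. It is nonzero, because $b_*\cQ_x=\cP_{a(x)}\neq0$. So the graph in question is the diagonal, which proves the claim.

By the construction of $\overline\cQ$, the restriction of $\cR(\overline\cQ)$ to $\tU\times X_\sigma$ is the extension by zero of $\cR(\cQ)$. The localization sequence for Grothendieck groups now gives
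\begin{equation}\label{K0}
[\cR(\overline\cQ)]=(-1)^n[\Delta_*\mathcal{L}]+\varepsilon\qquad\text{in }K_0(X_\sigma\times X_\sigma).
\end{equation}
Here $\mathcal{L}$ is a line bundle on $X_\sigma$, and $\varepsilon$ is a combination of sheaves supported on $\partial\times X_\sigma$, where $\partial=X_\sigma\setminus\tU$.

We apply the cohomological Fourier--Mukai transforms of both sides of \eqref{K0} to a class $\gamma\in H^{n,0}(X_\sigma)$. These transforms are compatible with convolution, and they preserve the difference of the two Hodge indices \cite[\S5.2]{Huy06}. So they map $H^{n,0}$ to $H^{n,0}$. Classes of type $(k,k)$ with $k>0$ annihilate $H^{n,0}$. Hence the Todd classes play no role, and a kernel $\cE$ acts on $H^{n,0}$ through $\ch_n(\cE)$ alone. Since $\ch_n(\overline\cQ^\vee)=(-1)^n\ch_n(\overline\cQ)$, the left side of \eqref{K0} sends $\gamma$ to $(-1)^nu^tu(\gamma)$. The kernel $\Delta_*\mathcal{L}$ fixes $\gamma$. Finally, $\ch_n(\varepsilon)$ is a combination of classes of subvarieties of $\partial\times X_\sigma$. The holomorphic form $p^*\gamma$ vanishes on a resolution of each of them, because $\dim\partial<n$. So $\varepsilon$ sends $\gamma$ to $0$, and $u^tu(\gamma)=\gamma$.
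\end{proof}

It remains to compute $u(\alpha)$. Let $M$ and $N$ be smooth quasi-projective schemes of pure dimension $n$. Let $\cE\in D(M\times N)$ have support proper over $N$, and let $\lambda:\cE\otimes q^*\omega_N\to\cE\otimes p^*\omega_M$ be a morphism.

\begin{lem}[Trace lemma]\label{trace}
One can attach to each such pair a function $w(\cE,\lambda)\in H^0(N,\cO_N)$, depending linearly on $\lambda$, with the following properties.
\begin{itemize}
\item[a)] It is unchanged if $M$ is replaced by an open subset $M'$ such that $M'\times N$ contains the support of $\cE$.
\item[b)] It commutes with \'etale base change on $N$.
\item[c)] If $a:M\to M_0$ is finite \'etale, then $w\bigl((a\times\id)_*\cE,(a\times\id)_*\lambda\bigr)=w(\cE,\lambda)$.
\item[d)] Let $M$ and $N$ be projective, let $\alpha\in H^0(M,\omega_M)$, and let $\beta$ be a nowhere vanishing $n$-form on an open subset $N'\subset N$. Then the holomorphic form $q_*(p^*\alpha\cup\ch_n(\cE))$ is equal on $N'$ to $w(\cE|_{M\times N'},\,p^*\alpha/q^*\beta)\cdot\beta$.
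\end{itemize}
\end{lem}

This is a formal consequence of the description of Chern characters by Atiyah classes. The proof is given in Appendix~\ref{app}.

\begin{proof}[Proof of Theorem~\ref{link}]
We may assume that $\kappa(X)\geq0$. Put $c(\theta)=w(\cP,\theta^{-1})$. This is a regular function on $Y$, hence a constant, and it does not involve $\sigma$. On $\tV$ we have
\[
\frac{u(\alpha)}{\beta}
=w\Bigl(\overline\cQ|_{X_\sigma\times\tV},\frac{p^*\alpha}{q^*\beta}\Bigr)
=w\Bigl(\cQ,\frac{p^*\alpha}{q^*\beta}\Bigr)
=w\bigl((\id\times b)^*\cP|_{U\times\tV},\,\theta^{-1}\bigr)
=c(\theta).
\]
The first equality is Lemma~\ref{trace} d), and the second is a). The third is c) together with Lemma~\ref{lift}. The last follows from a), b) and \eqref{proper}.

By Lemma~\ref{isometry}, $u$ is injective on $T(X_\sigma)$, so $c(\theta)\neq0$. By linearity, $c(t\theta)=t^{-1}c(\theta)$ for $t\in\C^*$. We can therefore choose $\theta$ with $c(\theta)=1$. For this choice, and for every $\sigma$, the map $u$ satisfies all three conditions of Definition~\ref{def-link}.
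\end{proof}

\section{Pluricanonical Frames and Birational Isotriviality}

We now turn to the main theorem.

\begin{thm}\label{main}
Let $X$ be a projective manifold, and let $f:\cY\to S$ be a smooth projective morphism with connected fibers onto an irreducible variety. Assume that some fiber has a good minimal model. Assume also that the set $\Sigma$ of $s\in S$ for which $Y_s$ is birational to a Fourier--Mukai partner of $X$ is Zariski dense. Then any two fibers of $f$ are birational.
\end{thm}

We use the following four results.
\begin{itemize}
\item[(1)] Plurigenera are constant in a smooth projective family over a smooth connected base \cite{Siu}. Hence the sheaves $f_*\omega^m_{\cY/S}$ are locally free and commute with base change.
\item[(2)] If one fiber of such a family has a good minimal model, then so does every fiber, and the family has a good minimal model over the base \cite[Theorem~1.2]{HMX}.
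\item[(3)] Let $h:\cY\to C$ be a surjective morphism of projective manifolds with connected fibers, whose geometric generic fiber $F$ has a good minimal model. Then $\kappa(\cY,\omega_{\cY/C})\geq\kappa(F)+\Var(h)$ \cite[Theorem~1.1]{Kaw85}. Here $\Var(h)\geq0$, with equality exactly when $F$ is birational to a variety defined over $\C$.
\item[(4)] If two smooth proper families over a smooth connected curve have birational generic fibers, then their fibers over each closed point are birational \cite[Theorem~1]{KT}.
\end{itemize}

\begin{lem}\label{curve}
Let $\cY^\circ\to C^\circ$ be a smooth projective family of manifolds with good minimal models over a smooth connected curve, and let $m\geq1$. Suppose that for every positive multiple $l$ of $m$ there is a subspace $E_l\subset H^0(\cY^\circ,\omega^l_{\cY^\circ/C^\circ})$ such that
\begin{itemize}
\item[a)] the restriction $E_l\to R_l(Y_c)$ is bijective for every $c\in C^\circ$;
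\item[b)] the function $c\mapsto\|\tau_c\|$ is constant for every $\tau\in E_l$.
\end{itemize}
Then, after a finite base change, the family is birational over the base to a product.
\end{lem}

\begin{proof}
The hypotheses are preserved by finite base change and by shrinking $C^\circ$. By semistable reduction we may assume that the family extends to a morphism $h:\cY\to C$ of projective manifolds whose fibers are reduced normal crossing divisors.

Let $l$ be a positive multiple of $m$, and let $s\in H^0(\cY,\omega^l_{\cY/C})$. By a), $s$ is given over $C^\circ$ by a regular map $g:C^\circ\to E_l$. By b), the space $E_l$ carries a pseudonorm independent of $c$, and $\|s_c\|=\|g(c)\|$.

Let $t$ be a coordinate centered at a point of $C\setminus C^\circ$. Near a point of the fiber $t=0$, choose coordinates with $t=z_0\cdots z_r$. There $\omega_{\cY/C}$ is generated by a section whose restriction to the smooth fibers is
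\[
\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_r}{z_r}\wedge dz_{r+1}\wedge\dots\wedge dz_n .
\]
On the part of $Y_t$ lying in the unit polydisc we have $|t|\leq|z_j|\leq1$ for $1\leq j\leq r$. Covering the special fiber by finitely many such charts, we obtain
\[
\|g(t)\|=\|s_t\|=O\bigl(\bigl|\log|t|\bigr|^n\bigr)\qquad(t\to0).
\]
The pseudonorm on $E_l$ is comparable to the power $2/l$ of a norm. So $g$ has no pole on $C$, and is therefore constant.

We have shown that $h^0(\cY,\omega^l_{\cY/C})\leq\dim E_l=\dim R_l(Y_c)$ for all positive multiples $l$ of $m$. Hence $\kappa(\cY,\omega_{\cY/C})\leq\kappa(Y_c)$. By (2) and (3), $\Var(h)=0$, which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Chow's lemma and resolution of singularities, we may assume that $S$ is smooth and quasi-projective. By (2) all fibers have good minimal models. For each $s\in\Sigma$, Theorem~\ref{link} and the birational invariance of Definition~\ref{def-link} give an isomorphism of graded rings
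\[
\varphi_s:R(X)\longrightarrow R(Y_s)
\]
such that $(X,\sigma)$ is linked to $(Y_s,\varphi_s(\sigma))$ for every nonzero homogeneous $\sigma$ of positive degree. In particular $\kappa(X)\geq0$ and $R(X)$ is finitely generated. Fix $m$ such that $H=R_m(X)$ generates $\bigoplus_kR_{km}(X)$.

Let $\mathbf{E}\to S$ be the total space of the vector bundle $H^*\otimes f_*\omega^m_{\cY/S}$. Each $\varphi_s|_H$ is a point of $\mathbf{E}$ over $s$. Since $\Sigma$ is dense, the Zariski closure of these points has an irreducible component which dominates $S$. Let $B$ be the smooth locus of that component. The set $\Sigma_B$ of points $\varphi_s|_H$ lying in $B$ is Zariski dense in $B$.

Put $\cY_B=\cY\times_SB$. There is a tautological linear map $H\to H^0(\cY_B,\omega^m_{\cY_B/B})$, and it induces maps
\[
\Sym^kH\longrightarrow H^0(\cY_B,\omega^{km}_{\cY_B/B}).
\]
Each $\varphi_s$ is multiplicative. So an element of the kernel of $\Sym^kH\to R_{km}(X)$ gives a section which vanishes over $\Sigma_B$, hence identically. For every positive multiple $l$ of $m$ we thus obtain a linear map
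\[
\psi:R_l(X)\longrightarrow H^0(\cY_B,\omega^l_{\cY_B/B})
\]
which specializes to $\varphi_s$ at the point $\varphi_s|_H$ of $\Sigma_B$. Lemma~\ref{constant} now gives
\[
\|\psi(\sigma)_b\|=\|\sigma\|\qquad\text{for all }\sigma\in R_l(X)\text{ and all }b\in B.
\]
In particular each map $R_l(X)\to R_l(Y_b)$ is injective. By (1) the two spaces have the same dimension, so it is bijective. Therefore the pull back of $\cY_B$ to any smooth connected curve mapping to $B$ satisfies the hypotheses of Lemma~\ref{curve}.

Let $S^\circ\subset S$ be a dense open subset contained in the image of $B$, and fix $s_0\in S^\circ$. Given $s\in S$, choose a morphism $C\to S$ from a smooth connected curve whose image contains $s_0$ and $s$. The projection $C\times_SB\to C$ is dominant. So after replacing $C$ by a finite cover, a dense open subset of $C$ lifts to $B$. By Lemma~\ref{curve}, after one more finite cover the smooth family $\cY\times_SC$ is birational over $C$ to a product $F\times C$, where $F$ is a projective manifold. By (4), both $Y_s$ and $Y_{s_0}$ are birational to $F$.
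\end{proof}

\begin{proof}[Proof of Corollary~\ref{B}]
By resolution of singularities, generic smoothness and Noetherian induction, there is a smooth projective morphism $\cY\to S$ with connected fibers, with $S$ of finite type, such that each member of the collection is birational to a fiber. Let $\Sigma$ be the set of $s$ for which $Y_s$ is birational to a member. The closure of $\Sigma$ has finitely many irreducible components. By Theorem~\ref{main}, each of them contributes one birational class.
\end{proof}

\section{Partners with Semi-ample Canonical Sheaf}

To deduce Theorem~\ref{C} we need two lemmas. The first is well known.

\begin{lem}\label{semiample}
If $\omega_X$ is semi-ample, then so is $\omega_Y$ for every Fourier--Mukai partner $Y$ of $X$.
\end{lem}

\begin{proof}
Suppose $\omega_X^m$ is globally generated. Given $y\in Y$, choose $(x,y)\in Z$ and $\sigma\in R_m(X)$ with $\sigma(x)\neq0$. By \eqref{support}, $\varphi_\theta(\sigma)$ does not vanish at $y$.
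\end{proof}

\begin{lem}\label{iso}
Let $\cY\to S$ be a smooth projective morphism onto an irreducible variety. Suppose that all fibers are birational to a projective manifold $F$ with nef canonical sheaf. Then there is a dense open subset of $S$ over which any two fibers with nef canonical sheaf are isomorphic.
\end{lem}

\begin{proof}
The graphs of the birational maps $F\dashrightarrow Y_s$ are parametrized by countably many locally closed subvarieties of the relative Hilbert scheme of $F\times\cY\to S$. Their images cover $S$, so one of them dominates $S$. We obtain a dominant morphism $S'\to S$ from a smooth irreducible affine variety, and a birational map $F\times S'\dashrightarrow\cY_{S'}$ over $S'$. Resolve this map as
\[
F\times S'\xleftarrow{\ \pi\ }\mathcal{G}\xrightarrow{\ \rho\ }\cY_{S'}.
\]
Let $A$ be a relatively ample divisor on $\cY_{S'}$, and put $A'=\pi_*\rho^*A$. After shrinking $S'$, we may assume that $\mathcal{G}$ is smooth over $S'$, that all $\pi_s$ and $\rho_s$ are birational, and that $A'_s=\pi_{s*}\rho_s^*A_s$ for all $s\in S'$.

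Let $s,t\in S'$ be such that $\omega_{Y_s}$ and $\omega_{Y_t}$ are nef. A birational map between projective manifolds with nef canonical sheaves is an isomorphism in codimension one. So $A'_s$ and $A'_t$ are the strict transforms of $A_s$ and $A_t$ on $F$. They are algebraically equivalent, and $\rho_{t*}\pi_t^*$ preserves algebraic equivalence. Hence the strict transform of $A_s$ on $Y_t$ is algebraically equivalent to $A_t$, and so it is ample. The map $Y_s\dashrightarrow Y_t$ therefore identifies the section rings of two ample divisors, and is an isomorphism. Any dense open subset of $S$ contained in the image of $S'$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Let $\cY\to S$ be a smooth projective morphism with connected fibers, with $S$ of finite type. Let $\Sigma$ be the set of $s$ for which $Y_s$ is a partner of $X$. We must show that these fibers form finitely many isomorphism classes. We use Noetherian induction on $S$, and may assume that $S$ is an irreducible variety in which $\Sigma$ is dense.

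By Lemma~\ref{semiample}, the fibers over $\Sigma$ have semi-ample canonical sheaf, so they are their own good minimal models. By Theorem~\ref{main}, all fibers are birational to one of them. By Lemma~\ref{iso}, the partners lying over some dense open subset of $S$ are all isomorphic. The induction hypothesis applies to the complement of that subset.

For the last assertion, note that $K_Y\cdot L^{n-1}\geq0$. The polarized manifolds with given $L^n$ and $K_Y\cdot L^{n-1}$ are bounded by the theorem of Koll\'ar and Matsusaka \cite{KM}.
\end{proof}

\begin{rmk}
In Theorem~\ref{main} one cannot conclude that every fiber is itself a partner of $X$, even if a dense set of fibers are. Let $F$ be a K3 surface with a Zariski dense orbit $\mathrm{Aut}(F)\cdot x$, and consider the family of blow-ups $\mathrm{Bl}_sF$, $s\in F$. The fibers over this orbit are isomorphic to $X=\mathrm{Bl}_xF$. But the family contains uncountably many isomorphism classes, and by \cite{AT} only countably many of them are partners of $X$.
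\end{rmk}

\appendix
\section{The Trace Lemma}\label{app}

For Atiyah classes and traces of complexes we refer to \cite[\S10.1]{HL}.

\begin{proof}[Proof of Lemma~\ref{trace}]
The Atiyah class of $\cE$ has two components, according to the splitting $\Omega^1_{M\times N}=p^*\Omega^1_M\oplus q^*\Omega^1_N$. Let
\[
A(\cE):\cE\longrightarrow\cE\otimes q^*\Omega^1_N[1]
\]
be the second one. It is the class of the sequence of first order principal parts relative to $M$. Composition and exterior product give $A(\cE)^n:\cE\to\cE\otimes q^*\omega_N[n]$. Then $\lambda\circ A(\cE)^n$ lies in $\mathrm{Ext}^n(\cE,\cE\otimes p^*\omega_M)$.

The complex $R\mathcal{H}om(\cE,\cE)$ is acyclic outside the support $\Gamma$ of $\cE$. So the trace of this element is defined in $H^n_\Gamma(M\times N,p^*\omega_M)$. Since $\Gamma$ is proper over $N$, there is an integration along the fibers
\[
\int_q:H^n_\Gamma(M\times N,p^*\omega_M)\longrightarrow H^0(N,\cO_N).
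\]
We set
\[
w(\cE,\lambda)=\epsilon_n\int_q\tr\bigl(\lambda\circ A(\cE)^n\bigr),
\]
where $\epsilon_n$ is a nonzero constant depending only on $n$, to be fixed below.

Property a) is excision. Property b) holds because each step of the construction commutes with \'etale base change on $N$.

For c), put $h=a\times\id$, and represent $\cE$ by a bounded complex of vector bundles. The exact functor $h_*$ commutes with forming principal parts in the direction of $N$. So $A(h_*\cE)=h_*A(\cE)$. For an endomorphism $\xi$ of a vector bundle we have $\tr(h_*\xi)=\mathrm{Tr}_h(\tr\xi)$, where $\mathrm{Tr}_h$ is the sum over the sheets of $h$. Applying this identity term by term, we get
\[
\tr\bigl(h_*\lambda\circ A(h_*\cE)^n\bigr)=\mathrm{Tr}_h\tr\bigl(\lambda\circ A(\cE)^n\bigr)
\]
in cohomology with supports in $h(\Gamma)$. Summing over the sheets does not change the integral along the fibers, which proves c).

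For d), recall that the class of $\ch_n(\cE)$ in $H^n(M\times N,\Omega^n_{M\times N})$ is a universal nonzero multiple of the trace of the $n$-th power of the full Atiyah class. Exterior multiplication by $p^*\alpha$ kills every term involving $p^*\Omega^1_M$. So $p^*\alpha\cup\ch_n(\cE)$ is a universal nonzero multiple of
\[
p^*\alpha\otimes\tr\bigl(A(\cE)^n\bigr)\in H^n(M\times N,\,p^*\omega_M\otimes q^*\omega_N).
\]
On this group the Gysin map $q_*$ is integration along the fibers. Dividing by $\beta$ over $N'$, we obtain d) for a suitable choice of $\epsilon_n$.
\end{proof}

\end{document}
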